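\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\MM}{{\mathsf M}}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Weyl law for resonances in scattering by a convex obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Weyl asymptotics of order $r^n$ for the scattering resonances of a smooth convex obstacle, in sectors of arbitrary opening, for almost every Robin boundary condition $\partial_\nu u+\gamma u=0$. The obstacle is any convex domain in the plane or any convex body of revolution in odd dimension. In the second case the number of all resonances of modulus at most $r$ is asymptotic to $C_\OO r^n$, with $C_\OO>0$. In the plane we obtain the same law for the Dirichlet problem outside almost every strictly convex obstacle, with a constant given by a free boundary problem for the support function.
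\end{abstract}

\section{Introduction and Statement of Results}

Let $\OO\subset\RR^n$ be a bounded convex open set with smooth boundary $X$, and put $K=\overline\OO$. For a real $\gamma\in C^\infty(X)$, let $P^{(\gamma)}$ be $-\Delta$ on $\RR^n\setminus K$ with the boundary condition $\partial_\nu u+\gamma u=0$. The kernel of $(P^{(\gamma)}-\zeta^2)^{-1}$ continues meromorphically from $\Im\zeta>0$ to $\CC$ for odd $n$, and to the logarithmic plane for even $n$. Its poles are the resonances. We count them with multiplicity:
\[
N(r,\vartheta)=\#\{\zeta:\ 1\leqslant|\zeta|\leqslant r,\ -\vartheta\leqslant\arg\zeta<0\},\qquad 0<\vartheta<\pi .
\]
For odd $n$, $N(r)$ is the number of all resonances with $|\zeta|\leqslant r$.

Much is known near the real axis when $\OO$ is strictly convex. There are no resonances above a cubic curve, by Harg\'e--Lebeau \cite{HL} for the Dirichlet condition and by Jin \cite{J1} for the Robin condition. If the curvature is pinched, the first resonances below that curve form bands, and each band obeys a Weyl law of order $r^{n-1}$; see Sj\"ostrand--Zworski \cite{SZ} and Jin \cite{J2}.

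The total number of resonances is expected to be of the higher order $r^n$. The upper bound $O(r^n)$ is due to Melrose \cite{M} in odd dimensions and to Vodev \cite{V} in even dimensions, where Christiansen \cite{C3} showed that the exponent is optimal. Whether there is an asymptotic formula, as for eigenvalues, is a basic question of the subject; see the survey \cite{Z2}. Such a formula is known for the ball (Stefanov \cite{St}) and for a class of radial potentials (Zworski \cite{Z1}). Christiansen \cite{C2} and Dinh--Vu \cite{DV} extended the radial asymptotics to most potentials supported in a ball, and Cunningham \cite{Cu} has recent results in this direction that include even dimensions. In all of these the leading constant comes from separation of variables. Sj\"ostrand \cite{Sj} proved a Weyl law for random potentials with strictly convex support, but only in a thin neighbourhood of the real axis. We know of no published asymptotic formula for $N(r)$ for an obstacle other than the ball.

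In this paper we prove such a formula under the assumption
\begin{equation}\label{A}
\text{$n=2$, or $n$ is odd and $\OO$ is invariant under the group $O(n-1)$ fixing the $x_1$-axis.}
\end{equation}
No curvature condition is imposed, and $\gamma$ need not be symmetric. The constant is expressed through the singular values $s_j$ of the operator $T_\lambda$ on $L^2(K)$ with kernel
\[
T_\lambda(x,y)=\int_{S^{n-1}}e^{i\lambda(x-y)\cdot\omega}\,d\omega .
\]
To give a meaning to ``almost every'', let $e_j$ be a real orthonormal basis of Laplace eigenfunctions on $X$, ordered by eigenvalue. Let $Y_j$ be independent and uniformly distributed in $[-1,1]$, and put
\[
p=\sum_{j\geqslant1}e^{-\log^2j}\,Y_je_j .
\]
All realizations of $p$ lie in one compact subset of $C^\infty(X)$.

\begin{thm}\label{main}
Assume \eqref{A}. For $0<\theta<\pi$ the limit
\begin{equation}\label{H}
H(\theta)=\lim_{r\to\infty}r^{-n}\sum_j\log^+s_j(T_{re^{i\theta}})
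\end{equation}
exists and is a positive continuous function of $\theta$. Let $\gamma_0\in C^\infty(X;\RR)$, $\kappa>0$ and $\gamma=\gamma_0+\kappa p$. Then, almost surely, the resonances of $P^{(\gamma)}$ satisfy
\begin{equation}\label{weyl}
N(r,\vartheta)=\Big(\frac{H'(\vartheta)}{2\pi n}+\frac n{2\pi}\int_0^\vartheta H(\theta)\,d\theta-W_\OO\Big)r^n+o(r^n),\qquad
W_\OO=\frac{\Vol(B^n)\Vol(\OO)}{(2\pi)^n},
\end{equation}
at every $\vartheta$ where $H$ is differentiable, which is all but countably many. The coefficient is positive for $\vartheta>\pi/n$. If $n$ is odd then, almost surely,
\begin{equation}\label{total}
N(r)=C_\OO r^n+o(r^n),\qquad C_\OO=\frac n{2\pi}\int_0^\pi H(\theta)\,d\theta-2W_\OO>0 .
\end{equation}
\end{thm}

In the plane we may perturb the obstacle instead.

\begin{thm}\label{dirichlet}
Let $n=2$. Suppose that $X$ has positive curvature, and let $\kappa>0$ be so small that the same holds for all the curves $\{x+\kappa p(x)\nu(x):x\in X\}$. Then, almost surely, the Dirichlet resonances of the obstacle bounded by this curve satisfy \eqref{weyl}, where $H$ and $W$ are those of the perturbed obstacle.
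\end{thm}

\begin{rem}\label{formula}
Let $n=2$, let $X$ have positive curvature, and let $h_K(\xi)=\max_{x\in K}x\cdot\xi$. On the cylinder $(\alpha,\beta)\in(\RR/2\pi\ZZ)\times\RR$ put $\phi_\pm=h_K(\pm\xi)$, where
\[
\xi=\sin\theta\cosh\beta\,(\cos\alpha,\sin\alpha)+\cos\theta\sinh\beta\,(-\sin\alpha,\cos\alpha).
\]
We show in Section \ref{sv} that
\[
H(\theta)=\inf\ \frac1{2\pi}\sum_\pm\int\big(\tfrac12|\nabla v_\pm|^2+v_\pm\Delta\phi_\pm\big)\,d\alpha\,d\beta .
\]
The infimum is over nonnegative $v_\pm\in C_c^\infty$ such that $v_++v_-\geqslant\phi_++\phi_-$ on some curve going once around the cylinder.
\end{rem}

\begin{rem}
Assumption \eqref{A} is used only to prove that the limit \eqref{H} exists. We do not know whether it exists for a general convex body in $\RR^3$. We also make no claim about any particular $\gamma$, such as $\gamma=0$.
\end{rem}

The main difficulty is the existence of \eqref{H}. Under the Fourier--Laplace transform, $T_\lambda$ becomes a Hankel form on a weighted space of holomorphic functions. Its singular values are governed by an unknown contour of integration, which is not determined by symmetry. In Section \ref{model} we find this contour by solving an extremal problem, and we prove matching upper and lower bounds. The role of such contours goes back to Stahl \cite{Sta} and Gonchar--Rakhmanov \cite{GR}, and their use for singular values of Hankel operators to Parfenov \cite{Pa}. We compute volumes by the Bergman kernel method of Berman--Boucksom \cite{BB}. Section \ref{sv} deduces \eqref{H}. In Section \ref{lb} we show that, with high probability, the determinant whose zeros are the resonances is as large as the singular values allow. This follows the scheme of Hager--Sj\"ostrand \cite{HS} and Sj\"ostrand \cite{Sj}, including their use of complex symmetry, with a second variation argument to produce a good perturbation. Section \ref{pf} counts the zeros by subharmonicity, as in \cite{C2}. Two lemmas on solutions of the Helmholtz equation are proved in the Appendix.

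\section{Preliminaries}

Throughout, $\lambda=re^{i\theta}$ with $r$ large and, unless we say otherwise, $\theta$ in a compact subset of $(0,\pi)$. We assume $0\in\OO$, which is compatible with \eqref{A}.

\subsection{Singular values}
For an operator or a bilinear form $A$ on Hilbert spaces, put
\[
\Sigma(A)=\sum_j\log^+s_j(A)=\max_{l\geqslant0}\log\|\wedge^lA\| .
\]
Suppose that $s_j(A)\leqslant\exp(Cr-j^{1/d}/C)$. Then $A$ is the sum of an operator of rank $O(r^d)$ and one of trace norm at most $e^{-r}$. Multiplying $A$ by $r^C$ changes $\Sigma(A)$ by $O(r^d\log r)$.

Replacing $e^{i\lambda x\cdot\omega}$ by its Taylor polynomials gives, for all $|\lambda|\leqslant r$,
\begin{equation}\label{decay}
s_j(T_\lambda)\leqslant\exp\big(Cr-j^{1/(n-1)}/C\big),\qquad \|T_\lambda\|\leqslant Ce^{C|\Im\lambda|}.
\end{equation}
The first bound also holds on any other bounded set, and for derivatives of the kernel restricted to $X\times X$. We write $\Sigma_K(\lambda)=\Sigma(T_\lambda)$. It increases with $K$, and $\Sigma_{tK}(\lambda)=\Sigma_K(t\lambda)+O(r^{n-1})$.

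\subsection{Boundary integral operators}\label{bie}
Let $G_\zeta$ be the outgoing fundamental solution of $-\Delta-\zeta^2$. For $0<\arg\lambda<\pi$ and $\zeta=e^{-i\pi}\lambda$,
\begin{equation}\label{jump}
G_\zeta(x-y)=G_\lambda(x-y)+c_n\lambda^{n-2}T_\lambda(x,y),\qquad c_n\neq0 .
\end{equation}
In the Robin case, let $\mathcal Bu=\partial_\nu u+\gamma u$ and let $\mathcal L(\zeta)$ be the single layer potential. In the Dirichlet case, let $\mathcal Bu=u|_X$ and let $\mathcal L(\zeta)$ be the double layer potential. Taking exterior limits, put $A(\zeta)=\mathcal B\mathcal L(\zeta)$. This operator on $L^2(X)$ is $\mp\frac12$ plus a weakly singular integral operator. We use three standard facts; see \cite[Chapter 9]{T} and \cite[Appendix C]{DZ}.

(i) The integral part of $A(\lambda)$ has norm $O(1/r)$, by Schur's test. The exterior problem at $\lambda$ is elliptic with parameter, so its solution operator is bounded by a power of $r$ in Sobolev norms.

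(ii) For nonreal $\zeta$, $\mathcal L(\zeta)$ maps densities bijectively onto outgoing solutions. The inverse is the jump between the outgoing solution and the interior solution with the same Dirichlet data (Neumann data for the double layer). Hence the nonreal characteristic values of $A$ are the resonances, with the same multiplicities.

(iii) There are no resonances with $\zeta>0$. There the formula for the inverse in (ii) shows that $A^{-1}$ has only simple poles. The kernel of $A(\zeta)$ is isomorphic to the interior Dirichlet (respectively Neumann) eigenspace. So the number of characteristic values in $(0,r]$ is $W_\OO r^n+o(r^n)$. For odd $n$ the same holds on the negative axis.

\subsection{Weighted spaces of holomorphic functions}
Let $Z$ be $\CC$ or $\CC/2\pi\ZZ$, and let $\phi\in C^\infty(Z)$ satisfy $\Delta\phi>0$. We write $\HH(r\phi)$ for the holomorphic functions in $L^2(Z,e^{-2r\phi})$. By H\"ormander's theorem, if $g$ is supported in a fixed compact set, then $\bar\partial u=g$ has a solution with $\|u\|\leqslant Cr^{-1/2}\|g\|$ in this $L^2$ space.

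The Bergman density is $b_{r\phi}=\sum|f_j|^2e^{-2r\phi}$, where $f_j$ is an orthonormal basis of $\HH(r\phi)$. It satisfies
\begin{equation}\label{berg}
b_{r\phi}\leqslant Cr\ \text{ on compact sets},\qquad r^{-1}b_{r\phi}\to\Delta\phi/2\pi\ \text{ pointwise}.
\end{equation}
The upper bounds follow from the mean value inequality, and the lower bound from correcting a cut-off Gaussian by H\"ormander's theorem; see \cite{Be}.

\subsection{Solutions of the Helmholtz equation}
On $\CC^n$ put $\phi_\theta(\omega)=h_K(-\Im(e^{i\theta}\omega))$. This is a convex Lipschitz function. On the quadric $Q=\{\omega\in\CC^n:\omega\cdot\omega=1\}$ we have $|\Im(e^{i\theta}\omega)|^2=\sin^2\theta+|\Im\omega|^2$. Hence
\begin{equation}\label{comp}
C^{-1}|\omega|\leqslant\phi_\theta(\omega)\leqslant C|\omega|\qquad\text{on }Q .
\end{equation}
Let $\mathcal A_\lambda$ be the space of the functions $\hat a(\omega)=\int_Ke^{i\lambda x\cdot\omega}a(x)\,dx$ on $Q$, where $a\in L^2(K)$, with the quotient norm. The nonzero singular values of $T_\lambda$ are those of the form
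\begin{equation}\label{form}
(f,g)\longmapsto\int_{S^{n-1}}f(\omega)g(-\omega)\,d\omega\qquad\text{on }\mathcal A_\lambda\times\mathcal A_\lambda .
\end{equation}
Clearly $|f|\leqslant Ce^{r\phi_\theta}\|f\|_{\mathcal A_\lambda}$. The converse is a form of Ehrenpreis' fundamental principle.

\begin{lem}\label{pw}
If $f$ is holomorphic on $Q$ and $|f|\leqslant e^{r\phi_\theta}$, then $\|f\|_{\mathcal A_{(1+\epsilon)\lambda}}\leqslant C_\epsilon r^C$ for every $\epsilon\in(0,1)$.
\end{lem}

Fix a large ball $U\supset K$ centred at $0$. Let $\mathcal V$ be the space of solutions $v\in L^2(U)$ of $(\Delta+\lambda^2)v=0$, with the norm
\[
\|v\|_{\mathcal V}^2=\|v\|^2_{L^2(K)}+e^{-2C_0r}\|v\|_{L^2(U)}^2 .
\]

\begin{lem}\label{markov}
If $U$ is large enough and $C_0$ is fixed, then $|\partial^\alpha v|\leqslant r^{C_\alpha}\|v\|_{\mathcal V}$ on the complex $r^{-3}$-neighbourhood of $K$.
\end{lem}

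\section{Estimates for a model Hankel form}\label{model}

We treat two cases together.
\begin{itemize}
\item[(I)] $Z=\CC/2\pi\ZZ$, $\Gamma_0=\RR/2\pi\ZZ$, $\varpi=1$ and $k=m=0$. A \emph{contour} is a closed curve homologous to $\Gamma_0$.
\item[(II)] $Z=\CC$, $\Gamma_0=[-1,1]$, $\varpi=1-z^2$, $k>0$, and $m=m(r)$ is an integer with $0\leqslant m-kr\leqslant C$. A \emph{contour} is a path from $-1$ to $1$.
\end{itemize}
Each end of $Z$ is conformally a half-cylinder, with coordinates $\alpha\in\RR/2\pi\ZZ$ and $\beta\to+\infty$. We call $\phi\in C^\infty(Z)$ \emph{regular} if $\Delta\phi>0$ and, on each end, $\phi\to+\infty$ and $(\partial_\alpha^2+\partial_\beta^2)\phi\geqslant1$ for large $\beta$. Given regular $\phi_1,\phi_2$, put $\HH_i=\HH(r\phi_i)$ and
\[
B(f,g)=\int_{\Gamma_0}fg\,\varpi^m\,dz,\qquad f\in\HH_1,\ g\in\HH_2 .
\]
Truncating Fourier or Taylor series shows that restriction from $\HH_i$ to a compact set has singular values at most $e^{Cr-j/C}$. So the same bound holds for $B$. We also put
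\[
\Phi=\phi_1+\phi_2+k\log|\varpi|,\qquad J_i(v)=\frac1{2\pi}\int_Z\big(\tfrac12|\nabla v|^2+v\Delta\phi_i\big).
\]

\begin{thm}\label{hankel}
We have $r^{-2}\Sigma(B)\to\mathcal J$. Here $\mathcal J$ is the infimum of $J_1(v_1)+J_2(v_2)$ over nonnegative $v_i\in C_c^\infty(Z)$ such that $v_1+v_2\geqslant\Phi$ on some contour.
\end{thm}

\subsection{The extremal problem}
Call $(v_1,v_2,E)$ \emph{admissible} if $E$ is a compact Hausdorff limit of contours, the $v_i\in H^1(Z)$ are nonnegative with compact support, and $v_1+v_2\geqslant\Phi$ quasi-everywhere on $E$. We write
\[
\psi_i=\phi_i-v_i,\qquad w=\Phi-v_1-v_2=\psi_1+\psi_2+k\log|\varpi| .
\]
The derivative of $J_i$ at $v_i$ is $\Delta\psi_i/2\pi$.

\begin{lem}\label{exist}
The functional $J_1+J_2$ has an admissible minimizer for which the $v_i$ are bounded, the $\psi_i$ are subharmonic, and $w\leqslant0$ everywhere on $E$.
\end{lem}

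\begin{proof}
First fix $E$ and take $M>\max(0,\sup_E\Phi)$. Let $\bar v=\min(M,\frac12(\beta_1-\beta)_+^2)$ on the ends and $\bar v=M$ elsewhere. For large $\beta_1$ we have $\bar v=M$ on $E$ and $\Delta\bar v\leqslant\Delta\phi_i$. With $e=(v_i-\bar v)_+$,
\[
2\pi\big(J_i(v_i)-J_i(v_i-e)\big)=\tfrac12\textstyle\int|\nabla e|^2+\langle\Delta\phi_i-\Delta\bar v,e\rangle\geqslant0 .
\]
Replacing $v_i$ by $v_i-e$ preserves admissibility. So we may assume $0\leqslant v_i\leqslant\bar v$, and the minimum for fixed $E$ is attained by convexity. Since $v_i$ may be increased, $\Delta\psi_i\geqslant0$. We use the subharmonic representatives of the $\psi_i$.

Now take a minimizing sequence $E_l$ with these minimizers. The $E_l$ stay in a compact set. Indeed, suppose that $E_l$ reaches $\beta=R$ on an end. Then it meets every circle $\beta=\mathrm{const}\in[R-1,R]$, or else it lies in $\beta>R-1$ and meets every line $\alpha=\mathrm{const}$. On almost every such circle or line, one of the $v_i$ is at least $M_R=\frac12\inf_{\beta\geqslant R-1}\Phi$ somewhere. On a unit segment starting at that point, $\int(\frac12|v_i'|^2+v_i)\geqslant M_R/4$ for large $R$. So $J_1+J_2\geqslant M_R/C$, and $M_R\to\infty$.

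We may therefore use one $\bar v$ for all $l$, and assume that $E_l\to E$ and that the $v_{i,l}$ converge weakly in $H^1$. It remains to show that the limit $w$ satisfies $w(z_0)\leqslant0$ for $z_0\in E$ with $\varpi(z_0)\neq0$. We use the argument behind \v Sver\'ak's theorem \cite{Sv}. Let $\rho$ be small. For large $l$, every circle about $z_0$ with radius in $(\rho^2,\rho)$ meets the connected set $E_l$. By the Courant--Lebesgue lemma, for a set of radii of positive measure the oscillation of $w_l$ on the circle is at most $C|\log\rho|^{-1/2}$. Almost every one of these circles contains a point where $w_l\leqslant0$. The maximum principle gives $w_l\leqslant C|\log\rho|^{-1/2}$ on the disc of radius $\rho^2$. The same then holds for $w$, and we let $\rho\to0$.
\end{proof}

We fix such a minimizer. The sets $\Omega_i=\{v_i>0\}$ are open, because the $v_i$ are lower semicontinuous. Put $\Omega=\Omega_1\cap\Omega_2\setminus\{\varpi=0\}$.

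\subsection{The structure of the minimizer}

\begin{lem}\label{struct}
There is a finite measure $\mu$, carried by $\Omega$, such that $\Delta\psi_i=2\pi\mu$ on $\Omega_i$ for $i=1,2$. Near $\mu$-almost every point there are a holomorphic coordinate $\tau=s+it$ and a holomorphic function $\mathcal X$ such that
\begin{equation}\label{local}
w=2|t|,\qquad\psi_1=|t|+\Re\mathcal X,\qquad \mu=\pi^{-1}ds\ \text{ on }\{t=0\}.
\end{equation}
\end{lem}

\begin{proof}
Let $0\leqslant\eta\in C_c^\infty(\Omega_1)$ be small. The pair $(v_1-\eta,v_2+\eta)$ is admissible, so $\Delta\psi_1\leqslant\Delta\psi_2$ on $\Omega_1$. If the support of $\eta$ misses $E$, or lies in the open set $\{w<0\}$, then $(v_1-\eta,v_2)$ is admissible as well. Hence
\begin{equation}\label{carried}
\Delta\psi_1|_{\Omega_1}\ \text{ is carried by }E\cap\{w=0\}.
\end{equation}
The same statements hold with the indices exchanged.

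We claim that $\Delta\psi_1$ does not charge $F=\Omega_1\cap\{w=0\}\cap\{v_2=0\}$. At a point of $F$, the function $\psi_2$ touches the smooth function $\phi_2$ from below. By Jensen's formula, the $\Delta\psi_2$-mass of a disc of radius $\rho$ about that point is $O(\rho^2)$. So $\Delta\psi_1|_F\leqslant\Delta\psi_2|_F$ is absolutely continuous. Next, $\psi_1+\phi_2+k\log|\varpi|$ vanishes on $F$, and its Laplacian is at least $\Delta\phi_2>0$. If the Laplacian of a function is a measure, its absolutely continuous part vanishes almost everywhere on each level set \cite[Theorem 1.1]{APR}. Thus $F$ has measure zero, which proves the claim. By symmetry we obtain $\mu$, and $\chi=\frac12(\psi_1-\psi_2)$ is harmonic in $\Omega$.

Let $\Psi_\epsilon$ be the flow of a vector field with compact support in $\Omega$. Replace $w$ by $w\circ\Psi_\epsilon$ and $E$ by $\Psi_\epsilon^{-1}E$, keeping $\chi$ fixed. The new $v_i$ equal $v_i\circ\Psi_\epsilon+O(\epsilon)$ on the support of the field, so the new triple is admissible for small $\epsilon$. Since $\log|\varpi|$ is harmonic in $\Omega$, the change in $J_1+J_2$ equals the change in $\frac1{8\pi}\int|\nabla w|^2$. So the Dirichlet integral of $w$ is stationary under inner variations. This says that the Hopf differential $(\partial_zw)^2\in L^1_{\rm loc}$ is holomorphic in $\Omega$.

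On a component of $\Omega$ where it vanishes identically, $\mu=0$. Otherwise its zeros are isolated, and $\mu$ has no atoms because $\psi_1$ is bounded there. Near any other point, choose $\tau$ with $(\partial_\tau w)^2=-1$. Then $\partial_sw=0$ and $|\partial_tw|=2$ almost everywhere. Being subharmonic, $w$ is a convex function of $t$. So it is linear, or it equals $2|t-t_0|+c$. In the second case $c=0$ by \eqref{carried}. Finally $\psi_1-w/2$ is harmonic, which gives \eqref{local}.
\end{proof}

Fix $\epsilon>0$. By Lemma \ref{struct} we can choose finitely many rectangles
\[
R_j=\{|s|<\ell_j+3d,\ |t|<3d\},\qquad 0<d\leqslant\epsilon/6,
\]
with disjoint closures in $\Omega$, such that \eqref{local} holds near $\overline{R_j}$ and
\begin{equation}\label{mass}
\textstyle\sum_j2\ell_j/\pi\geqslant\mu(Z)-\epsilon .
\end{equation}

\begin{lem}\label{chain}
For every $\epsilon'>0$ there is a contour $\Gamma\subset\{w<\epsilon'\}$ which, as a $1$-chain, equals $n_j$ times the segment $\{t=0\}$ inside each $R_j$, with $n_j\in\ZZ\setminus\{0\}$.
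\end{lem}

\begin{proof}
Near $\overline{R_j}$ we have $E\subset\{t=0\}$. Take a polygonal contour in the $\eta$-neighbourhood of $E$, transversal to the $\partial R_j$. It meets $\partial R_j$ only on the two vertical sides, close to $t=0$. Replace each of its arcs in $R_j$ by a path with the same endpoints that runs along these sides and along $\{t=0\}$. For small $\eta$ the resulting contour lies in $\{w<\epsilon'\}$. It has the required form for some integers $n_j$.

Suppose that $n_j=0$ for one $j$ and a sequence $\eta\to0$. The chain is then supported on a finite graph that misses $R_j$ and lies within $O(\eta)$ of $E$. Decompose it into simple paths and cycles. One of these, suitably oriented, is a contour. In the limit we get a set $E'\subset E\setminus R_j$ such that $(v_1,v_2,E')$ is again a minimizer. Then \eqref{carried} gives $\mu(R_j)=0$, a contradiction.
\end{proof}

\subsection{The upper bound}
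Let $\eta_\delta$ be a radial mollifier, and put
\[
v_{i,\delta}=(1-\sqrt\delta)\,v_i*\eta_\delta,\qquad\varphi_i=\phi_i-v_{i,\delta}.
\]
For small $\delta$ we have $\Delta\varphi_i>0$ and $\psi_i-C\delta\leqslant\varphi_i\leqslant\phi_i$. By upper semicontinuity,
\begin{equation}\label{ongamma}
\varphi_1+\varphi_2+k\log|\varpi|\leqslant2\epsilon'\quad\text{on }\Gamma
\end{equation}
once $\delta$ is small. Also $v_{i,\delta}\to v_i$ in $H^1$. Adding to $v_{1,\delta}$ a cutoff function of height $2\epsilon'$ gives a competitor for $\mathcal J$. Hence $\mathcal J=J_1(v_1)+J_2(v_2)$.

Let $\KK_i=\HH(r\varphi_i)$, and let $\iota_i:\HH_i\to\KK_i$ be the identity map. Then $\iota_i^*\iota_i-I$ is a nonnegative Toeplitz operator whose symbol has compact support. So
\begin{equation}\label{iota}
1\leqslant s_j(\iota_i)^2\leqslant1+e^{Cr-j/C},
\end{equation}
uniformly in $\delta$. Differentiate the logarithm of the determinant along the weights $\phi_i-\sigma v_{i,\delta}$, and use \eqref{berg}:
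\begin{equation}\label{volume}
\Sigma(\iota_i)=\tfrac12\log\det\iota_i^*\iota_i=r\int_0^1\!\!\int_Zv_{i,\delta}\,b_{r(\phi_i-\sigma v_{i,\delta})}\,d\sigma=r^2J_i(v_{i,\delta})+o(r^2).
\end{equation}
Moving the integration to $\Gamma$ and using \eqref{ongamma}, we get for large $r$
\begin{equation}\label{bounded}
|B(f,g)|\leqslant e^{3\epsilon'r}\|f\|_{\KK_1}\|g\|_{\KK_2}.
\end{equation}
Only $O(r)$ singular values of $B$ exceed $1$. Taking exterior powers therefore gives $\Sigma(B)\leqslant\Sigma(\iota_1)+\Sigma(\iota_2)+C\epsilon'r^2$. Hence $\limsup r^{-2}\Sigma(B)\leqslant\mathcal J$.

\subsection{The lower bound}
Choose $c_0>0$ with $5c_0\leqslant d^2$ and $v_i\geqslant5c_0$ on all the $R_j$. Put $\epsilon_1=\min(\epsilon,c_0)$ and $\epsilon'=\epsilon_1/10$. We then choose $\Gamma$, then $\delta$ small, and finally $r$ large. Let $\mathcal P_i$ be the span of the singular vectors of $\iota_i$ with singular value at least $e^{2\epsilon_1r}$. We show that $B$ is nondegenerate on almost all of $\mathcal P_1\times\mathcal P_2$.

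\emph{The dimension of $\mathcal P_i$.} For $f\in\mathcal P_i$,
\[
\int_{\{v_{i,\delta}\leqslant\epsilon_1\}}|f|^2e^{-2r\varphi_i}\leqslant e^{2\epsilon_1r}\|f\|^2_{\HH_i}\leqslant e^{-2\epsilon_1r}\|f\|^2_{\KK_i}.
\]
Summing over an orthonormal basis gives $(1-o(1))\dim\mathcal P_i\leqslant\int\min(v_{i,\delta}/\epsilon_1,1)\,b_{r\varphi_i}$. As $\delta\to0$, convergence in $H^1$ gives
\[
\int\min(v_{i,\delta}/\epsilon_1,1)\,\Delta\varphi_i\longrightarrow\int\min(v_i/\epsilon_1,1)\,\Delta\psi_i\leqslant2\pi\mu(Z).
\]
By \eqref{berg} we conclude that
\begin{equation}\label{dim}
\dim\mathcal P_i\leqslant r(\mu(Z)+\epsilon).
\end{equation}

\emph{Wave packets.} Let $r'=(1-\epsilon)r$. In $R_j$, for each $s_l\in(\pi/r')\ZZ\cap[-\ell_j,\ell_j]$, put
\[
u_l=\frac{\sin r'(\tau-s_l)}{r'(\tau-s_l)}\,e^{-r(\tau-s_l)^2},\qquad
f_l^0=u_le^{r\mathcal X},\qquad g_l^0=u_le^{-r\mathcal X}\varpi^{-m}\frac{d\tau}{dz}.
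\]
By \eqref{mass}, the total number $N'$ of packets is at least $r(\mu(Z)-C\epsilon)$. We have $f_l^0g_{l'}^0\varpi^mdz=u_lu_{l'}\,d\tau$. By \eqref{local},
\[
|f_l^0|e^{-r\psi_1}+|g_l^0|e^{-r\psi_2}\leqslant C|u_l|e^{-r|t|}\leqslant Ce^{-r(\epsilon|t|/2+(s-s_l)^2)} .
\]
This is $O(e^{-5c_0r})$ outside $\{|s|<\ell_j+d,\ |t|<d\}$.

Multiply by a cutoff function supported in $R_j$ and equal to $1$ on $\{|s|<\ell_j+2d,\ |t|<2d\}$. Then correct by H\"ormander's theorem with the weights $\varphi_i\geqslant\psi_i-C\delta$. We obtain holomorphic functions $f_l$ on $Z$ with
\begin{equation}\label{norms}
\|f_l\|_{\KK_1}\leqslant e^{\epsilon'r},\qquad\|f_l\|_{\HH_1}\leqslant e^{-4c_0r}.
\end{equation}
By the mean value inequality, $|f_l-1_{R_j}f_l^0|\leqslant e^{r\varphi_1-4c_0r}$ on $\Gamma$. The functions $g_l$ satisfy the corresponding bounds. By Lemma \ref{chain} and \eqref{ongamma}, the matrix $B(f_l,g_{l'})$ is, up to $O(e^{-3c_0r})$, block diagonal with blocks $n_j\int_\RR u_lu_{l'}\,ds$.

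The $u_l$ are real on $\RR$. If $u=\sum a_lu_l$, then $u(s_l)=a_l$ and $|u'|\leqslant Cr^2\max|a_l|$ on $\RR$. Hence $\int|u|^2ds\geqslant r^{-3}|a|^2/C$. So all singular values of the matrix are at least $r^{-3}/C$.

The orthogonal projections onto $\mathcal P_i$ are the same for both norms. By \eqref{norms}, they change $f_l$ and $g_l$ by at most $e^{-2c_0r}$ in the $\KK_i$ norms. By \eqref{bounded}, they change the matrix entries by $O(e^{-c_0r})$. It follows that $B|_{\mathcal P_1\times\mathcal P_2}$, measured in the $\KK_i$ norms, has $N'$ singular values at least $e^{-3\epsilon'r}$.

\emph{Conclusion.} By \eqref{iota}, the singular values of $\iota_i$ outside $\mathcal P_i$ contribute at most $C\epsilon r^2$ to $\Sigma(\iota_i)$. By \eqref{dim}, $\dim\mathcal P_i-N'\leqslant C\epsilon r$. So the smallest singular value of $\wedge^{N'}(\iota_i|_{\mathcal P_i})$ is at least $\exp(\Sigma(\iota_i)-C\epsilon r^2)$. Therefore
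\[
\Sigma(B)\geqslant\log\big\|\wedge^{N'}B|_{\mathcal P_1\times\mathcal P_2}\big\|_{\HH_1\times\HH_2}\geqslant\Sigma(\iota_1)+\Sigma(\iota_2)-C\epsilon r^2 ,
\]
with $C$ independent of $\epsilon$. Together with \eqref{volume}, this proves Theorem \ref{hankel}. \qed

\section{The singular values of $T_\lambda$}\label{sv}

\begin{thm}\label{limit}
Under \eqref{A}, the limit \eqref{H} exists locally uniformly in $\theta\in(0,\pi)$. The function $H$ is continuous and positive, $H(\pi-\theta)=H(\theta)$, and $H(0+)=0$.
\end{thm}

\subsection{The plane}
We identify $Q$ with $\CC/2\pi\ZZ$ by $\omega=(\cos z,\sin z)$, where $z=\alpha+i\beta$. Then $\phi=\phi_\theta\circ\omega$ is subharmonic, and $|\nabla\phi|\leqslant C\cosh\beta\leqslant C'\phi$ by \eqref{comp}. Given $\epsilon>0$, mollify $\phi$ and add a small multiple of $\cosh\beta$. This gives a regular weight $\phi'$ with
\[
\phi+c_\epsilon\cosh\beta\leqslant\phi'\leqslant(1+\epsilon)\phi,\qquad|\nabla\phi'|\leqslant C\cosh\beta .
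\]
By the mean value inequality, $|f|\leqslant Cre^{(1+2\epsilon)r\phi}\|f\|_{\HH(r\phi')}$. With Lemma \ref{pw} we get
\[
\mathcal A_\lambda\subset\HH(r\phi')\subset\mathcal A_{(1+3\epsilon)\lambda},
\]
and both inclusions have norm $O(r^C)$. The form \eqref{form} on $\HH(r\phi')$ is the form $B$ of case (I), with $\phi_1=\phi'$ and $\phi_2=\phi'(\cdot+\pi)$. Theorem \ref{hankel} gives
\[
\Sigma_K(\lambda)-o(r^2)\leqslant r^2\mathcal J\leqslant\Sigma_K((1+3\epsilon)\lambda)+o(r^2).
\]
So the upper limit of $r^{-2}\Sigma_K(\lambda)$ is at most $(1+3\epsilon)^2$ times its lower limit, and the limit exists.

Suppose now that $X$ has positive curvature, and let $\xi$ be as in Remark \ref{formula}, so that $\phi=h_K(-\xi)$. Then $\Delta\phi=\varrho|\xi||\nabla\arg\xi|^2$, where $\varrho$ is the radius of curvature, and $\partial_\alpha\arg\xi=1$. So $\phi$ is itself regular. The inclusions $\mathcal A_{(1-\epsilon)\lambda}\subset\HH(r\phi)\subset\mathcal A_{(1+\epsilon)\lambda}$ then give the formula in Remark \ref{formula}.

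\subsection{Bodies of revolution}
Decompose $L^2(K)$ by spherical harmonics in $x'=(x_2,\dots,x_n)$. Then
\[
\Sigma_K(\lambda)=\sum_{m\geqslant0}d_m\Sigma_m(\lambda),\qquad d_m\sim2m^{n-3}/(n-3)! ,
\]
where $\Sigma_m$ is computed on the functions $a=a_0(x_1,|x'|)(x_2+ix_3)^m$, paired with their complex conjugates. Write $z=\omega_1$ and $\omega_\pm=\omega_2\pm i\omega_3$. For such $a$ we have $\hat a=F(z)\omega_+^m$ with $F$ entire. Conversely, if $F(z)\omega_+^m\in\mathcal A_\lambda$, then its preimage of least norm has this form, by equivariance. The pairing \eqref{form} of $F(z)\omega_+^m$ with $G(z)\omega_-^m$ is
\[
\pm c_m\int_{-1}^1F(z)G(-z)(1-z^2)^{m+(n-3)/2}dz,\qquad C^{-1}(1+m)^{-n}\leqslant c_m\leqslant C .
\]
Evaluating at points with $\omega_+=2$ gives $|F|\leqslant2^{-m}e^{Cr}\|a\|$ for $|z|\leqslant2$. Hence $\Sigma_m\leqslant Cr^2$ for all $m$, and $\Sigma_m=0$ for $m\geqslant Cr$.

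Fix $k>0$, let $m=\lceil kr\rceil$, and put
\[
\phi^k(z)=\min\{\phi_\theta(\omega)-k\log|\omega_+|:\ \omega\in Q,\ \omega_1=z\}.
\]
By \eqref{comp}, the minimum is attained and $\phi^k$ is bounded below. At a minimum point, $|\omega_+|\geqslant\langle z\rangle/C$. For bounded $z$ this follows from $\phi_\theta\geqslant0$. For large $z$, note that $\phi_\theta$ is invariant under $O(n-1)$. So $|\omega_+|$ is maximal on the orbit, and hence at least $|\omega'|/\sqrt2\geqslant|1-z^2|^{1/2}/\sqrt2$. Moving $z$ and adjusting only $\omega_-$ now shows that $\phi^k$ is Lipschitz.

The largest subharmonic minorant $\tilde\phi$ of $\phi^k$ is then Lipschitz and bounded below. So $\phi'=\tilde\phi*\eta_\delta+\delta\langle z\rangle$ is regular, and
\[
\tilde\phi+\delta\langle z\rangle\leqslant\phi'\leqslant\phi^k+C\delta\langle z\rangle .
\]
If $\hat a=F\omega_+^m$, then $|F|\leqslant C\|a\|e^{r\phi^k}$. Since $\log|F|$ is subharmonic, the same holds with $\tilde\phi$ in place of $\phi^k$. Hence $\|F\|_{\HH(r\phi')}\leqslant C\|a\|$. Conversely, given $\epsilon>0$, for small $\delta$ we have by \eqref{comp}
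\[
|F(z)\omega_+^m|\leqslant Cre^{(1+\epsilon)r\phi_\theta}\|F\|_{\HH(r\phi')}\qquad\text{on }Q .
\]
The same bounds hold for $G$, by the reflection $x_3\mapsto-x_3$. Lemma \ref{pw} and case (II) of Theorem \ref{hankel} therefore give a number $\mathcal J_{k,\epsilon}$ with
\[
\Sigma_m(\lambda)-o(r^2)\leqslant r^2\mathcal J_{k,\epsilon}\leqslant\Sigma_m((1+2\epsilon)\lambda)+o(r^2).
\]
Write the sum over $m$ as $r$ times an integral over $k$ in a bounded interval. Apply Fatou's lemma along sequences realizing the upper and the lower limit. This gives
\[
\limsup r^{-n}\Sigma_K(\lambda)\leqslant(1+2\epsilon)^n\liminf r^{-n}\Sigma_K(\lambda),
\]
so the limit exists.

\subsection{Dependence on the angle}
If $\phi_\theta\leqslant t\phi_{\theta'}$ on $Q$, then Lemma \ref{pw} gives
\[
\Sigma_K(re^{i\theta})\leqslant\Sigma_K\big((1+\epsilon)tre^{i\theta'}\big)+O(r^{n-1}\log r).
\]
By \eqref{comp} we can take $t=1+C|\theta-\theta'|$. This gives local uniformity and continuity. It also reduces positivity to the case $\theta=\pi/2$. There we replace $K$ by a ball $B(0,\rho)\subset K$. On spherical harmonics of degree $l$, the singular value is a constant multiple of $r^{2-n}\int_0^\rho I_{l+n/2-1}(rs)^2s\,ds$. This exceeds $e^{r/C}$ for $l\leqslant r/C$, so $H(\pi/2)>0$. Finally, $T_{-\bar\lambda}=\overline{T_\lambda}$, and \eqref{decay} gives $H(\theta)\leqslant C\sin\theta$. This proves Theorem \ref{limit}. \qed

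\section{Lower bounds on the determinant}\label{lb}

For $\zeta=e^{-i\pi}\lambda$ put
\[
D(\zeta)=\det\big(A(\zeta)A(\lambda)^{-1}\big).
\]
This is defined by \eqref{jump} and fact (i). We fix a Robin problem, or a planar Dirichlet problem, and perturb it by a function $q$. In the Robin case, $q$ is added to $\gamma$. In the Dirichlet case, $X$ is displaced by $q\nu_0$, where $\nu_0$ is the normal field of the reference curve in Theorem \ref{dirichlet}. We write $D_q$ for the perturbed determinant and $\|q\|$ for the $C^2$ norm. All constants are uniform over the compact families of problems in Theorems \ref{main} and \ref{dirichlet}.

\subsection{Reduction to a symmetric matrix}
The kernel $c_n\lambda^{n-2}T_\lambda(x,y)$ defines a symmetric operator $\TT:\mathcal V^*\to\mathcal V$. Embed $\mathcal V$ isometrically in $L^2(K)\oplus L^2(U)$. If $C_0$ is large, every block of $\TT$ other than the $(K,K)$ block has trace norm at most $e^{-2r}$. So $\TT$ is the sum of an operator of rank $N_0=O(r^{n-1})$ and one of trace norm $O(e^{-r})$, and
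\[
\Sigma(\TT)=\Sigma_K(\lambda)+O(r^{n-1}\log r).
\]
Let $\mathcal B'v$ be $v|_X$ in the Robin case and $\partial_\nu v$ in the Dirichlet case. By \eqref{jump} and the identity $\det(I+ST)=\det(I+TS)$,
\[
D=\det(I+\MM\TT),\qquad\MM:\mathcal V\to\mathcal V^*,\qquad\MM(v,v')=\int_X\mathcal B'v'\;A(\lambda)^{-1}\mathcal Bv .
\]

\begin{lem}\label{matrix}
The operator $\MM_q$ is symmetric and holomorphic for complex $q$ with $\|q\|<r^{-3}$, and $\|\MM_q\|\leqslant r^C$ there. Its derivative at $0$ in the direction $q$ is
\[
(v,v')\longmapsto\pm\int_Xq\,\mathcal Rv\,\mathcal Rv',
\]
where $\mathcal R$ is linear, $\|\mathcal Rv\|_{C^1(X)}\leqslant r^C\|v\|_{\mathcal V}$ and $\|v\|_{L^2(K)}\leqslant r^C\|\mathcal Rv\|_{L^2(X)}$.
\end{lem}

\begin{proof}
In the Robin case, holomorphy and the bound follow from (i) and Lemma \ref{markov}. In the Dirichlet case, let $x_q$ parametrize the displaced curve, and let $n_q$ be its tangent vector rotated by a right angle. The double layer kernel is $G_\lambda'(d)\,d^{-1}(y_q-x_q)\cdot n_q(y)$, where $d^2=(x_q-y_q)\cdot(x_q-y_q)$. For complex $q$ we have $d=|x-y|(1+O(r^{-3}))$, and the scalar product with $n_q$ is $O(|x-y|^2)$. So the kernel is holomorphic in $q$ and obeys the same Schur bound. The traces $v(x_q)$ and $n_q\cdot\nabla v(x_q)$ are controlled by Lemma \ref{markov}.

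For real $q$, let $u=v-\mathcal L(\lambda)A(\lambda)^{-1}\mathcal Bv$ be the total field. Put $[u,u']=\int(u\,\partial_\nu u'-u'\partial_\nu u)$, integrated over any surface enclosing the obstacle. By Green's formula, $\MM(v,v')=-[u-v,v']$. The bracket vanishes on two elements of $\mathcal V$, and on two decaying solutions. So if $u$ and $u'$ are the total fields of $v$ and $v'$ for the parameters $q$ and $0$, then
\[
[u,u']=\MM_0(v',v)-\MM_q(v,v').
\]
For $q=0$ the left side vanishes, which proves symmetry. The same applies at any real $q$, and hence at complex $q$. Evaluating the bracket on the boundary gives the derivative. In the Robin case $\mathcal Rv=u|_X$. In the Dirichlet case, where by linearity it suffices to take $q>0$, we get Hadamard's formula with $\mathcal Rv=(\nu_0\cdot\nu)^{1/2}\partial_\nu u$.

The first bound on $\mathcal R$ follows from (i) and Lemma \ref{markov}. The second holds because, in $\OO$, Green's formula expresses $v$ by layer potentials of the Cauchy data of $u$.
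\end{proof}

Weyl's inequality now gives, for $\|q\|<r^{-3}$,
\begin{equation}\label{upper}
\log|D_q(\zeta)|\leqslant\Sigma_K(\lambda)+Cr^{n-1}\log r .
\end{equation}

\subsection{A perturbation with large determinant}

\begin{prop}\label{good}
There are $j_0\leqslant r^C$ and $q$ in the complex span of $e_1,\dots,e_{j_0}$ such that $\|q\|\leqslant r^{-4}$ and
\[
\log|D_q(\zeta)|\geqslant\Sigma_K(\lambda)-Cr^{n-1}\log r .
\]
The number $j_0$ depends only on $r$.
\end{prop}

\begin{proof}
We may assume $D_0\neq0$. Otherwise replace $\TT$ by $t\TT$ and let $t\to1$. At a point $q_1$ with $D_{q_1}\neq0$ put
\[
\Ss=\TT(I+\MM\TT)^{-1},\qquad L=\|\Ss\|,\qquad\MM=\MM_{q_1}.
\]
The operator $\Ss$ is symmetric, and $\Ss=\TT(I-\MM\Ss)$. So its trace norm is at most $r^C(1+L)$.

\emph{Step 1: a small determinant forces $L$ to be large.} Since $(I+\MM\TT)^{-1}=I-\MM\Ss$,
\[
\|f\|+\|\TT f\|\leqslant r^C(1+L)\|(I+\MM\TT)f\| .
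\]
Write $\TT=\TT_1+\TT_2$, where $\TT_1$ contains the $N_0$ largest singular values. Then $I+\MM\TT=(I+\MM\TT_2)F$. The first factor and its determinant are $1+o(1)$, and $F-I$ has rank at most $N_0$. Compute $\det F$ on the span of the range of $F-I$ and the first $N_0$ singular vectors of $\TT$. This space has dimension at most $2N_0$, so the min-max principle gives
\begin{equation}\label{g}
g(q_1):=\big(|D_{q_1}|e^{-\Sigma(\TT)}\big)^{1/2N_0}\geqslant r^{-C}(1+L)^{-1}.
\end{equation}

\emph{Step 2: a large $L$ forces a large second derivative.} Let $L\geqslant1$. We have
\begin{equation}\label{second}
\partial_q\partial_{q'}\log D=\tr(\Ss\,\partial_q\partial_{q'}\MM)-\tr(\Ss\,\partial_q\MM\,\Ss\,\partial_{q'}\MM).
\end{equation}
Let $\mathsf s(x,y)$ be the kernel of $\mathcal R\Ss\mathcal R^T$. It is symmetric, and $\|\mathsf s\|_{C^1}\leqslant r^CL$. The identity $\Ss=\TT(I-\MM\Ss)$ and symmetry show that the $(K,K)$ block of $\Ss$ has norm at least $L/2$. By the last bound of Lemma \ref{matrix}, $\sup|\mathsf s|\geqslant r^{-C}L$.

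Take smooth approximate delta functions of width $r^{-C'}$ at the two coordinates of a maximum point of $|\mathsf s|$. Project them onto $e_1,\dots,e_{j_0}$, where $j_0$ is a large fixed power of $r$, and normalize. We get $q,q'$ with $\|q\|=\|q'\|=1$ and
\[
\Big|\iint q(x)q'(y)\,\mathsf s(x,y)^2\,dx\,dy\Big|\geqslant2r^{-C_1}L^2 .
\]
This integral is the last trace in \eqref{second}, with the derivatives of $\MM$ taken at $0$ instead of $q_1$. By Cauchy's inequalities, that replacement costs at most $r^C\|q_1\|L^2$, and the first trace is at most $r^CL$. So there is $C_2\geqslant4$ such that
\[
|\partial_q\partial_{q'}\log D|\geqslant r^{-C_1}L^2\qquad\text{if }\|q_1\|\leqslant r^{-C_2},\ L\geqslant r^{C_2}.
\]
If $|D|\leqslant2|D_{q_1}|$ on the ball of radius $\rho$ about $q_1$, the left side is $O(\rho^{-2})$. After increasing $C_2$, it follows that some point within distance $r^{C_1}/L$ of $q_1$ has $|D|\geqslant2|D_{q_1}|$.

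\emph{Step 3: iteration.} Start from $q_1=0$, and let $C_3$ be large. As long as $g(q_1)\leqslant r^{-C_3}$, \eqref{g} and Step 2 give a step of length at most $r^{C_4}g(q_1)$ that multiplies $g$ by at least $2^{1/2N_0}$. Here $C_4$ does not depend on $C_3$. The lengths of all these steps add up to at most $CN_0r^{C_4-C_3}\leqslant r^{-C_2}$. So Step 2 remains applicable, and after finitely many steps $g>r^{-C_3}$.
\end{proof}

\subsection{The random perturbation}
We use Cartan's lemma in the following form \cite{L}. Let $f$ be holomorphic for $|t|\leqslant4$ with $|f|\leqslant1$, and suppose $|f(t_0)|\geqslant e^{-Y}$ for some $|t_0|\leqslant1$. Then, for $0<\epsilon\leqslant1/4$, we have $\log|f|\geqslant-CY\log(1/\epsilon)$ on the unit disc, outside discs whose radii add up to at most $\epsilon$.

\begin{prop}\label{random}
Fix $\zeta_0=\rho e^{-i\vartheta}$ with $\rho>0$ and $0<\vartheta<\pi$. In the setting of Theorem \ref{main} or \ref{dirichlet}, almost surely,
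\[
\liminf_{l\to\infty,\ l\in\mathbb N}\ l^{-n}\log|D(l\zeta_0)|\geqslant\rho^nH(\vartheta).
\]
\end{prop}

\begin{proof}
Let $r=l\rho$. Divide $[-1,1]^{j_0}$ into cubes of side $\delta=l^{-5}$. Condition on the $Y_j$ with $j>j_0$, and on the cube that contains $(Y_1,\dots,Y_{j_0})$. Take the problem at the centre of that cube as the unperturbed one. Call its obstacle $K_l$, and write $\Sigma=\Sigma_{K_l}(\lambda)$. The true determinant is
\[
F(y)=D_{q(y)},\qquad q(y)=\kappa\sum_{j\leqslant j_0}e^{-\log^2j}y_je_j,
\]
with $y$ uniform in $[-\delta/2,\delta/2]^{j_0}$. The bound \eqref{upper} holds for complex $y$ with $|y_j|\leqslant10\delta$.

We apply Cartan's lemma three times. First apply it to $t\mapsto D_{tq}$, with $q$ from Proposition \ref{good} and $\epsilon=e^{-C\log^2r}$. This gives a complex point $y'+iy''$ with $|y'_j|,|y''_j|\leqslant\delta/20$ at which
\[
\log|F|\geqslant\Sigma-Cr^{n-1}\log^3r .
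\]
Next apply it to $t\mapsto F(y'+ty'')$ with $t_0=i$. This gives a real point $y^*$ of the cube with the same bound, for a larger $C$. Finally, write $y=y^*+t(\tilde y-y^*)$ with $\tilde y$ on the boundary of the cube and $0\leqslant t\leqslant1$. Given $\tilde y$, the variable $t$ has density $j_0t^{j_0-1}\leqslant j_0$. Cartan's lemma with $\epsilon=r^{-2}/j_0$ gives
\[
\log|F(y)|\geqslant\Sigma-Cr^{n-1}\log^4r
\]
with probability at least $1-O(r^{-2})$.

In the Robin case $K_l=K$. In the Dirichlet case, for large $l$, $K_l$ contains $(1-\epsilon)$ times the true obstacle, for any fixed $\epsilon>0$. The Borel--Cantelli lemma and Theorem \ref{limit} complete the proof.
\end{proof}

\section{The Weyl law}\label{pf}

We now prove Theorems \ref{main} and \ref{dirichlet}. Let $\Lambda=\CC\setminus\{0\}$ for odd $n$, and $\Lambda=\{-\pi<\arg\zeta<\pi\}$ for $n=2$. We first replace $D$ by a function that is holomorphic across the real axis.

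Let $\zeta/l$ vary in a compact subset of $\Lambda$, and put $\rho=l^{-1-1/4n}$. Obtain $A_l(\zeta)$ from $A(\zeta)$ by multiplying the integral kernel by $\chi(|x-y|^2/\rho^2)$, where $\chi\in C_c^\infty(\RR)$ equals $1$ near $0$. By Schur's test, $A_l(\zeta)=\mp\frac12+o(1)$. So
\[
\mathcal D_l(\zeta)=\det\big(A(\zeta)A_l(\zeta)^{-1}\big)
\]
is holomorphic, and its zeros are the characteristic values of $A$.

Put $\lambda=\zeta$ in the closed upper half-plane and $\lambda=e^{i\pi}\zeta$ in the lower one. In both cases $F=A(\lambda)-A_l(\zeta)$ has a smooth kernel whose derivatives of order $j$ are $O(l^C\rho^{-j})$. Hence $s_j(F)\leqslant C_Ml^C(\rho j^{1/(n-1)})^{-M}$ for every $M$, and
\[
\textstyle\sum_j\log(1+Cs_j(F))=O(l^{n-1/2}).
\]
With \eqref{jump} and \eqref{decay}, this gives $\log|\mathcal D_l|\leqslant Cl^n$, uniformly up to the real axis. Away from the real axis, $A(\lambda)^{-1}$ is bounded by (i). So $\log|\det(A(\lambda)A_l(\zeta)^{-1})|=o(l^n)$ there. Thus, locally uniformly,
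\[
\log|\mathcal D_l|=o(l^n)\ \text{ for }\Im\zeta>0,\qquad\log|\mathcal D_l|=\log|D|+o(l^n)\ \text{ for }\Im\zeta<0 .
\]

Define a continuous function $u$ on $\Lambda$ by $u=0$ for $\Im\zeta\geqslant0$ and $u(\rho e^{-i\vartheta})=\rho^nH(\vartheta)$ for $0<\vartheta<\pi$. The subharmonic functions $u_l(\zeta)=l^{-n}\log|\mathcal D_l(l\zeta)|$ are locally bounded above and tend to $0$ in the upper half-plane. So they are relatively compact in $L^1_{\rm loc}(\Lambda)$. Let $u^*$ be a subharmonic limit of a subsequence. By \eqref{upper} and Theorem \ref{limit}, $u^*\leqslant u$.

Almost surely, Proposition \ref{random} holds at every point of a fixed countable dense subset of the lower half-plane. At these points $u^*\geqslant\limsup u_l\geqslant u$, the upper limit being taken along the subsequence. By upper semicontinuity, $u^*=u$. Hence, almost surely, $u_l\to u$ in $L^1_{\rm loc}(\Lambda)$. Taking Laplacians,
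\begin{equation}\label{measure}
l^{-n}\sum_{\mathcal D_l(\zeta)=0}\delta_{\zeta/l}\longrightarrow\frac1{2\pi}\Delta u=\frac1{2\pi}\,\rho^{n-1}d\rho\,(H''+n^2H)(d\vartheta),
\end{equation}
where $H$ is extended by zero to the upper half-plane.

In particular $H''+n^2H$ is a nonnegative measure. So $H$ is differentiable outside a countable set, and a ray carries no mass if $H$ is differentiable at its angle. Apply \eqref{measure} to dyadic annuli and sum. The number of zeros with $1\leqslant|\zeta|\leqslant r$ and $-\vartheta\leqslant\arg\zeta\leqslant0$ is
\[
\frac{r^n}{2\pi n}\Big(H'(\vartheta)+n^2\int_0^\vartheta H\Big)+o(r^n).
\]
By (ii) and (iii) of Section \ref{bie}, these zeros are the resonances together with $W_\OO r^n+o(r^n)$ real points. This proves \eqref{weyl}. For odd $n$ we integrate over the whole circle and subtract the real zeros on both half-axes, which gives \eqref{total}.

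It remains to check positivity. A solution of $H''+n^2H=0$ cannot be positive on an interval of length greater than $\pi/n$. Since $H>0$, the measure in \eqref{measure} charges the open sector $-\vartheta<\arg\zeta<0$ whenever $\vartheta>\pi/n$. All zeros in that sector are resonances. So the coefficients in \eqref{weyl} and \eqref{total} are positive as stated. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{pw}]
We use the Ohsawa--Takegoshi--Manivel theorem \cite{De} for the hypersurface $Q\subset\CC^n$, in the following form. If $\Psi$ is plurisubharmonic on $\CC^n$, then a holomorphic function $f$ on $Q$ has an entire extension $F$ with
\[
\int_{\CC^n}|F|^2e^{-\Psi}\langle\omega\rangle^{-C}\leqslant C\int_Q|f|^2e^{-\Psi}\langle\omega\rangle^{-2n},
\]
whenever the right side is finite. The constant $C$ depends only on $n$.

Take $\Psi=2r\phi_\theta$. The right side is then bounded. The mean value inequality on balls of radius $1/r$ gives $|F|\leqslant r^C\langle\omega\rangle^Ce^{r\phi_\theta}$. By the Paley--Wiener--Schwartz theorem, $F(\omega)=\langle a_0,e^{i\lambda x\cdot\omega}\rangle$, where $a_0$ is a distribution supported in $K$ with $\|a_0\|_{H^{-C}}\leqslant r^C$.

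For solutions of $(\Delta+\lambda^2)v=0$, interior elliptic estimates give $|\langle a_0,v\rangle|\leqslant C_\epsilon r^C\|v\|_{L^2((1+\epsilon)K)}$. So on these solutions $a_0$ is represented by a function in $L^2((1+\epsilon)K)$ of norm at most $C_\epsilon r^C$. Apply this to $v=e^{i\lambda x\cdot\omega}$ with $\omega\in Q$, and rescale $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{markov}]
Let $U=B(0,R)$ with $K\subset B(0,R/20)$. Green's formula, averaged over spheres near $\partial U$, extends $v$ holomorphically to the complex ball of radius $R/5$. The extension is bounded by $e^{Cr}\|v\|_{L^2(U)}$. So for $C'$ large, the Taylor polynomial $v_1$ of degree $C'r$ satisfies
\[
|v-v_1|\leqslant e^{-(C_0+1)r}\|v\|_{L^2(U)}\leqslant e^{-r}\|v\|_{\mathcal V}
\]
on the complex ball of radius $R/10$. Cauchy's inequalities handle the derivatives of $v-v_1$.

By Markov's inequality on the convex body $K$, each derivative increases the supremum norm on $K$ of a polynomial of degree $C'r$ by a factor at most $Cr^2$. It follows that $\sup_K|v_1|\leqslant r^C\|v_1\|_{L^2(K)}\leqslant2r^C\|v\|_{\mathcal V}$. Taylor expansion of $v_1$ at points of $K$ then gives the stated bounds on the $r^{-3}$-neighbourhood.
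\end{proof}

\end{document}
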